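\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cl}[1]{\mathsf{#1}}

\title{Distance Does Not Imply Decoding:\\ Bounded Distance Decoding is NP-Hard, Even for Good LDPC Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

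\begin{document}
\maketitle

\begin{abstract}
Decoding algorithms for expander-based codes are typically obtained by turning a proof of distance into an algorithm. We ask whether distance alone is enough for efficient decoding, and show that it is not, even when the errors are an arbitrarily small constant fraction of the distance. The best earlier NP-hardness result we know of, by Dumer, Micciancio and Sudan, needs more errors than half the distance. We prove the following results:
\begin{itemize}
\item Bounded distance decoding of binary linear codes is NP-hard under randomized reductions, as conjectured by Vardy [STOC 1997]. This holds for LDPC codes of any rate, with distance arbitrarily close to the Gilbert--Varshamov bound, and for every constant fraction $\eps>0$ of errors.
\item Unless NP has randomized quasi-polynomial time algorithms, such codes of block length $N$ cannot be decoded in polynomial time even from a $2^{-(\log N)^{1-\gamma}}$ fraction of errors, for any $\gamma>0$.
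\item Every explicit family of binary linear codes can be decoded in polynomial time up to half its designed distance if and only if $\cl{P}=\cl{UP}$. If $\cl{P}\neq\cl{UP}$ (for instance, if factoring is hard), there is an explicit family of good LDPC codes, with unconditionally proved distance, which cannot be decoded in polynomial time from any constant fraction of errors.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

A code with minimum distance $d$ determines the transmitted codeword from any word with fewer than $d/2$ errors. For the standard constructions of codes, this fact is matched by an efficient algorithm, and the algorithm usually follows the proof of distance. Algebraic decoders rest on counting the roots of polynomials. The decoders of Sipser and Spielman~\cite{SS96} and Z\'emor~\cite{Zem01} rest on the same expansion estimates that bound the distance of their codes.

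Jeronimo, Srivastava and Tulsiani~\cite{JST23} made this connection systematic. They showed that the distance proofs for Tanner codes, for the distance-amplified codes of Alon, Edmonds and Luby~\cite{AEL95} (AEL), and for the locally testable codes of~\cite{DELLM22} can be carried out in the Sum-of-Squares (SoS) proof system. They then converted such \emph{distance certificates} into list decoding algorithms up to the Johnson bound. Later work has taken AEL codes to list decoding capacity~\cite{JMST25}, and in near-linear time~\cite{ST25}.

These algorithms need the proof of distance to have a special form. It is natural to ask how much of this is necessary. Is there an algorithm that decodes every code of large distance, or every Low-Density Parity Check (LDPC) code of large distance? If not, does it help for the code to be explicit, so that we know a proof of its distance and can design a decoder for it alone? We answer both questions in the negative, under standard complexity assumptions.

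\subsection{Bounded Distance Decoding}

In the \emph{bounded distance decoding} problem, one is given a linear code with the promise that its minimum distance is at least $d$, together with a received word, and must correct fewer than $d/2$ errors. Finding the nearest codeword in a general code has been known to be NP-hard since the work of Berlekamp, McEliece and van Tilborg~\cite{BMT78}. However, their hard instances need many more errors than the code could ever correct, and so say little about the use of codes for communication.

Vardy~\cite{Var97} conjectured that the problem remains NP-hard within the unique decoding radius. Dumer, Micciancio and Sudan~\cite{DMS03} proved hardness, under randomized reductions, for $(1/2+\eta)\cdot d$ errors and any $\eta>0$. Their reduction embeds the instance in a Hamming ball containing exponentially many codewords, and so cannot work at radius below $d/2$. We know of no earlier NP-hardness result in that range.

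We show that the problem is hard at every constant fraction of the distance, and for codes with essentially the best known tradeoff between rate and distance. Below, $h$ denotes the binary entropy function, so that the Gilbert--Varshamov (GV) bound is given by $R=1-h(\delta)$.

\begin{theorem}[Informal version of Theorem~\ref{thm:np}]\label{thm:np-intro}
Fix a rate $R\in(0,1)$ and a distance $\delta\in(0,1/2)$ with $R<1-h(\delta)$, and let $\eps>0$. Unless $\cl{NP}=\cl{RP}$, no polynomial time algorithm decodes all binary LDPC codes of rate at least $R$ and distance at least $\delta$ from an $\eps$ fraction of errors. It is even hard to distinguish words that are $\eps$-close to the code from words that are $\delta$-far from it.
\end{theorem}

The sparsity of the parity checks depends on $R$ and $\delta$, but not on $\eps$. Under a quasi-polynomial time assumption, $\eps$ can be taken as small as $2^{-(\log N)^{1-\gamma}}$ for block length $N$. The theorem also rules out list decoding at any constant radius, since the list would contain the closest codeword.

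Randomness in the reduction is to be expected. A deterministic many-one reduction from SAT that always satisfies the promise would make the error vector a unique witness for satisfiability, and would imply $\cl{NP}=\cl{UP}$.

\subsection{Explicit Codes with Provable Distance}

In Theorem~\ref{thm:np-intro} the code is part of the input, and its distance is only promised. A code designer is in a better position: the family of codes is fixed, and its distance comes with a proof. We show that the complexity of decoding in this setting is captured exactly by the class $\cl{UP}$ of languages with unique witnesses.

\begin{theorem}[Informal version of Theorem~\ref{thm:up}]\label{thm:up-intro}
If $\cl{P}=\cl{UP}$, every explicit family of binary linear codes can be decoded in polynomial time up to half its designed distance. If $\cl{P}\neq\cl{UP}$, then for every $R<1$ there is an explicit family of binary LDPC codes, with rate at least $R$ and constant distance, which cannot be decoded in polynomial time from any constant fraction of errors.
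\end{theorem}

The distance of these codes is proved unconditionally, and the assumption is used only for hardness. Thus, unless $\cl{P}=\cl{UP}$, no method can convert \emph{arbitrary} proofs of distance into efficient decoders. The same reduction turns any injective one-way function into a family of good LDPC codes which are hard to decode \emph{on average} (Corollary~\ref{cor:owf}).

Our results do not reach a polynomially small fraction $N^{-c}$ of errors, and we leave this case open. At the other extreme, $O(\log N)$ errors can be corrected in randomized polynomial time in any linear code of constant distance, by erasing a random constant fraction of the coordinates.

\subsection{Our techniques}

We encode a solution of a system of quadratic equations as a sparse \emph{error vector}. The coordinates are indexed by products of $t$ affine forms, and a solution $z$ is encoded by evaluating every product at $z$. A random affine form is nonzero at $z$ with probability $1/2$, so this vector has density $2^{-t}$. The code itself is obtained by linearization. Its words are given by linear functionals on polynomials of degree $t$ which respect the equations. These are analogues, over $\F_2$, of the pseudoexpectations used in SoS-based decoding.

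The main step is to show that when the solution is unique, \emph{every other} such functional gives a vector of density $\Omega(0.7^t)$. For this, we multiply a functional by one affine form at a time, and track it \emph{modulo the evaluation at the true solution}. We prove that in this quotient, each multiplication is a linear map of rank at least two. The functional therefore survives each step with probability close to $3/4$, rather than $1/2$.

For Theorem~\ref{thm:up-intro}, the instance must enter only through the received word. We achieve this by running the same argument in two phases. Finally, a sequence of general transformations gives the codes high rate, large distance and sparse parity checks. These transformations use padding freely, and the resulting graphs are necessarily poor expanders.

\subsection{Related work}

The technique closest to ours is that of Austrin and Khot~\cite{AK14} for the minimum distance problem, later simplified by Bhattiprolu, Guruswami and Ren~\cite{BGR25}. They observed that in a tensor code, matrices of rank at least two are heavier than the lightest matrices of rank one by a factor of about $3/2$, and used rank-one matrices to encode solutions of quadratic equations. We use the same source of a gap. Those works amplify the gap between yes and no instances by tensoring. We need to amplify a different quantity, namely the ratio between the two smallest weights in a \emph{single} code, and tensoring does not increase this ratio.

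Recovering true solutions from moment matrices of low rank is the subject of the flat extension theorem of Curto and Fialkow~\cite{CF96}. Related arguments over $\F_2$ were used for hardness of approximation by Khot and Saket~\cite{KS17}. Our rank lemma is an elementary statement of this kind. The use of AEL amplification followed by Thommesen's random concatenation~\cite{Tho83}, to approach the GV bound while keeping local structure, is due to Gopi et al.~\cite{GKORS18}.

There is a large literature on approximating the distance from a word to a code, starting with~\cite{ABSS97} and including the recently announced polynomial-factor hardness~\cite{OAI26}. Versions in which the code may be preprocessed were studied in~\cite{BN90,FM04,Reg04}. As far as we know, none of these results gives hardness within the unique decoding radius. Hardness in that range is often \emph{assumed} for random codes in cryptography, and a worst-case version at very low noise is the starting point of the reduction of Brakerski et al.~\cite{BLVW19}. For random LDPC codes, Ghazi and Lee~\cite{GL18} proved lower bounds against LP and SDP hierarchies. We refer to~\cite{KR26} for a survey of recent algorithmic results on polynomial codes.

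\section{Preliminaries and Notation}

All codes are linear over $\F_2$. For $y\in\F_2^N$, we write $\wt(y)$ for the \emph{fraction} of nonzero coordinates, and $\Delta(y,\cC)=\min_{c\in\cC}\wt(y+c)$. The distance of a code is also fractional. A code is \emph{$w$-sparse} if it is presented by a parity check matrix with at most $w$ ones in each row and each column. An LDPC family is a family of $w$-sparse codes for a fixed $w$.

\begin{definition}[Explicit family]
An explicit family is a sequence of codes $\cC_i\subseteq\F_2^{N_i}$, along with an algorithm which, given $i$, runs in time $\poly(N_i)$ and outputs a parity check matrix for $\cC_i$ and a lower bound on its distance. This bound is called the designed distance. A decoder for the family receives $i$ and a word of length $N_i$.
\end{definition}

We also allow pairs of integers as indices.

\subsection{Polynomials and functionals}

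We work in the ring $\F_2[x_1,\ldots,x_n]/(x_i^2+x_i)$ of multilinear polynomials. Let $\cP_s$ denote the subspace of polynomials of degree at most $s$, so that $\cP_1$ is the space of affine forms. For $a\in\F_2^n$, let $\ev_a$ be the functional $p\mapsto p(a)$, on whichever space $\cP_s$ is under discussion. For a linear map $L$ from $\cP_s$ to a vector space and $\ell\in\cP_1$, we define the linear map $\ell\cdot L$ on $\cP_{s-1}$ by
\[
(\ell\cdot L)(p) ~=~ L(\ell p).
\]

A \emph{quadratic system} is a finite set $Q\subseteq\cP_2$, and its \emph{solutions} are its common zeros in $\F_2^n$.

\begin{definition}
A linear functional $L:\cP_s\to\F_2$ \emph{respects} $Q$ if $L(qp)=0$ for all $q\in Q$ and $p\in\cP_{s-2}$. For $s\le 1$ there is no condition.
\end{definition}

The functionals respecting $Q$ form a linear space. If $L$ respects $Q$, then so do $\ell\cdot L$ and the restrictions of $L$ to lower degrees. For $s\ge2$, the functional $\ev_a$ respects $Q$ exactly when $a$ is a solution.

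A Boolean circuit gives a quadratic system, with one variable for each input and each gate, and an equation $x_k+x_ix_j+1=0$ for each NAND gate. Solutions are in bijection with inputs to the circuit.

\subsection{Small-bias affine forms}

For every $n$, one can construct in time $\poly(n)$ a multiset $S_n\subseteq\F_2^n$ such that
\[
\Pr_{r\in S_n}[\langle r,v\rangle=1] ~\ge~ 7/15 \qquad\text{for all } v\ne0,
\]
by taking a $(1/15)$-biased set~\cite{NN93}. In particular, $S_n$ spans $\F_2^n$. Let $\cA$ be the multiset of affine forms $\langle r,x\rangle+b$ with $r\in S_n$ and $b\in\F_2$. When $n=0$, we take $\cA=\{0,1\}$. For every point $a$, we have $\Pr_{\ell\in\cA}[\ell(a)=1]=1/2$.

\begin{lemma}\label{lem:bias}
Let $T$ be a linear map on $\cP_1$. Then $\Pr_{\ell\in\cA}[T(\ell)\neq0]$ is at least $7/15$ if $T\ne0$, and at least $7/10$ if $T$ has rank at least two.
\end{lemma}

\begin{proof}
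Let $\varphi$ be a nonzero functional on $\cP_1$. If $\varphi(1)=1$, then $\varphi(\ell)$ is a uniform bit. Otherwise $\varphi(\ell)=\langle r,v\rangle$ for some $v\ne0$. In both cases $\Pr[\varphi(\ell)=1]\ge7/15$, which gives the first claim. If $T$ has rank at least two, there are three nonzero functionals $\varphi,\varphi',\varphi+\varphi'$ which vanish on the kernel of $T$. At most two of them equal $1$ at any $\ell$, and so $\Pr[T(\ell)\ne0]\ge\frac12\cdot3\cdot\frac7{15}=\frac7{10}$.
\end{proof}

\subsection{Expander-based codes}

\begin{theorem}[\cite{SS96}]\label{thm:ss}
For every $\eta>0$ there are $w_1,c_1,\delta_1>0$ such that, given $M$, one can construct in time $\poly(M)$ a $w_1$-sparse code with length in $[M,c_1M]$, rate at least $1-\eta$, and distance at least $\delta_1$.
\end{theorem}

An $(n,d,\lambda)$-expander is a $d$-regular bipartite multigraph with $n$ vertices on each side, whose biadjacency matrix has second singular value at most $\lambda d$. For every $\lambda>0$ there are arbitrarily large constants $d$ for which these can be constructed in polynomial time for all large $n$ (see~\cite{Alo21}).

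Given such a graph and an inner code of length $d$, the \emph{AEL map} takes a word with one block on each left vertex. It encodes each block with the inner code, writes the result on the incident edges, and collects the $d$ symbols at each right vertex into one large symbol.

\begin{theorem}[\cite{AEL95}; see also \cite{JST23}]\label{thm:ael}
Let the inner code be $\F_2$-linear with distance $\delta_{\mathrm{in}}$. If a word has a fraction $\alpha>0$ of nonzero blocks, then its image under the AEL map is nonzero on at least a fraction $\delta_{\mathrm{in}}-\lambda/\alpha$ of the right vertices.
\end{theorem}

\subsection{Unique witnesses}

A language is in $\cl{UP}$ if it has a polynomial time verifier that accepts at most one witness for each input. For example, the language of pairs $(M,j)$ for which the $j$-th bit of the least prime factor of $M$ is $1$ is in $\cl{UP}$, with the sorted prime factorization as the witness.

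\begin{theorem}[Valiant and Vazirani \cite{VV86}]\label{thm:vv}
There is a randomized polynomial time map from formulas of size $\nu$ to Boolean circuits, with the following properties. An unsatisfiable formula is always mapped to an unsatisfiable circuit. With probability $\Omega(1/\nu)$, a satisfiable formula is mapped to a circuit with exactly one satisfying input.
\end{theorem}

\section{Proof Overview}

We first describe the argument for a system $Q$ with exactly one solution $z$.

\paragraph{Decoding as a search for a sparse functional.}
Associate to a functional $L$ on $\cP_t$ the word with coordinates $L(\ell_1\cdots\ell_t)$, for $\ell_1,\ldots,\ell_t\in\cA$. The code consists of the words of functionals that respect $Q$ and satisfy $L(1)=0$. Gaussian elimination finds some $L_0$ that respects $Q$ and has $L_0(1)=1$, and we use its word as the received word. Since $L_0+\ev_z$ gives a codeword, the error is the word of $\ev_z$, which has weight $2^{-t}$ and reveals $z$. It remains to show that all nonzero codewords are much heavier.

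\paragraph{Why tensoring is not enough.}
Suppose a linear space has one word $e$ of weight $\rho$, and that its next lightest nonzero word $c$ has weight $\frac32\rho$. Its $t$-th tensor power contains both $e^{\otimes t}$ and $e^{\otimes(t-1)}\otimes c$, so the ratio is still at most $3/2$. The trouble is that a competitor can behave like the true solution in all factors but one. Functionals on a polynomial ring satisfy more relations than tensors do, namely commutativity and $x_i^2=x_i$, and we show that these rule out such behavior.

\paragraph{Working modulo the solution.}
Consider the sequence $L,\ \ell_1\cdot L,\ \ell_2\cdot\ell_1\cdot L,\ldots$ for random forms. If the map $\ell\mapsto\ell\cdot L$ has rank one, then $L$ is the evaluation at a point. This alone is not sufficient, since the sequence could arrive at $\ev_z$ after one step and then die with probability $1/2$ in each later step. We therefore ask for more: that the sequence stay outside $\{0,\ev_z\}$. We show that if $\ell\mapsto\ell\cdot L$ has rank at most one \emph{modulo} $\ev_z$, then $L$ is a combination of $\ev_z$ and one other evaluation. That evaluation would be a second solution. So the rank is at least two at every step, and Lemma~\ref{lem:bias} gives weight $\Omega(0.7^t)$.

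\paragraph{Moving the instance to the received word.}
Now let $Q$ describe the computation of an injective function, so that it has one solution for each input. We use products of $t$ forms in the output variables and $t$ general forms. Codewords come from functionals that vanish on polynomials in the outputs, and the value to be inverted is specified by a coset. While we multiply by output forms, there are two possibilities. Either every step has rank at least two, and we gain at every step, or the functional becomes concentrated on one output value. In the second case it respects a system with at most one solution, and we gain during the general forms instead.

\section{Weights of Functionals}

\subsection{The rank lemma}

The next lemma is stated for vector-valued maps, as this will be needed in Section~\ref{sec:codes}.

\begin{lemma}[Rank lemma]\label{lem:rank}
Let $s\ge2$, let $U$ be a vector space over $\F_2$, and let $L:\cP_s\to U$ be linear. Suppose there are a linear functional $\varphi:\cP_1\to\F_2$ and vectors $K(m)\in U$ such that
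\[
L(\ell m) ~=~ \varphi(\ell)\,K(m)
\]
for all $\ell\in\cP_1$ and all non-constant monomials $m$ of degree at most $s-1$. Then $L=v\cdot\ev_a+v'\cdot\ev_0$ for some $a\in\F_2^n$ and $v,v'\in U$.
\end{lemma}

\begin{proof}
It suffices to find $a$ and $v$ with $L(m)=m(a)\,v$ for all non-constant monomials $m$ of degree at most $s$, since we can then take $v'=L(1)+v$.

First suppose $\varphi(1)=0$. Taking $\ell=1$ shows that $L$ vanishes on non-constant monomials of degree at most $s-1$. Suppose that $L(x_ix_jm')\ne0$ for some monomial $x_ix_jm'$ of degree $s$. Writing this monomial as $x_i\cdot(x_jm')$ gives $\varphi(x_i)=1$, and writing it as $x_j\cdot(x_im')$ gives $K(x_im')\ne0$. Using $x_i^2=x_i$, we get
\[
L(x_im') ~=~ L(x_i\cdot x_im') ~=~ \varphi(x_i)\,K(x_im') ~\ne~ 0.
\]
This is a contradiction, as $x_im'$ is non-constant of degree $s-1$. So we can take $v=0$.

Now suppose $\varphi(1)=1$, and set $a_i=\varphi(x_i)$. Then $K(m)=L(m)$, so for every $i$ and every non-constant monomial $m$ of degree at most $s-1$,
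\begin{equation}\label{eq:peel}
L(x_im) ~=~ a_i\,L(m).
\end{equation}
Applying this repeatedly gives $L(x_jm)=m(a)\,L(x_j)$ whenever $m$ is a monomial of degree at most $s-1$ not containing $x_j$. If $L(x_j)=0$ for all $j$, we take $v=0$. Otherwise, fix $i$ with $v:=L(x_i)\ne0$. Equation~\eqref{eq:peel} with $m=x_i$ gives $a_i=1$. Hence, for every $j$,
\[
L(x_j) ~=~ a_i\,L(x_j) ~=~ L(x_ix_j) ~=~ a_j\,v.
\]
It follows that $L(m)=m(a)\,v$ for every non-constant monomial $m$ of degree at most $s$.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $s\ge2$ and let $L:\cP_s\to U$ be linear.
\begin{enumerate}
\item[(a)] If $\ell\mapsto\ell\cdot L$ has rank at most one, then $L=v\cdot\ev_a$ for some $a$ and $v$.
\item[(b)] Let $U=\F_2$ and $z\in\F_2^n$. If $\ell\mapsto\ell\cdot L$ has rank at most one as a map into $\cP_{s-1}^*/\mathrm{span}\{\ev_z\}$, then $L\in\mathrm{span}\{\ev_z,\ev_a\}$ for some $a$.
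\end{enumerate}
\end{corollary}

\begin{proof}
For (a), Lemma~\ref{lem:rank} gives $L=v\cdot\ev_a+v'\cdot\ev_0$. We are done unless $a$, $v$ and $v'$ are all nonzero. In that case, choose $i$ with $a_i=1$. Then $x_i\cdot L=v\cdot\ev_a$ and $(1+x_i)\cdot L=v'\cdot\ev_0$. These maps on $\cP_{s-1}$ are nonzero, and they differ at $x_i$. So the rank is at least two, a contradiction.

For (b), the substitution $x\mapsto x+z$ is a ring automorphism preserving every $\cP_s$, so we may assume $z=0$. Two functionals are equal modulo $\ev_0$ exactly when they agree on all non-constant monomials. Thus the hypothesis of Lemma~\ref{lem:rank} holds.
\end{proof}

\subsection{Functionals other than the solution are heavy}

For a functional $L:\cP_s\to\F_2$, define its normalized weight as
\[
\omega_s(L) ~=~ 2^s\cdot\Pr_{\ell_1,\ldots,\ell_s\in\cA}\big[L(\ell_1\cdots\ell_s)=1\big].
\]
Note that $\omega_s(\ev_a)=1$ for every $a$, and that
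\begin{equation}\label{eq:rec}
\omega_s(L) ~=~ 2\cdot\E_{\ell\in\cA}\big[\omega_{s-1}(\ell\cdot L)\big].
\end{equation}

\begin{lemma}\label{lem:nonzero}
For $s\ge1$, every nonzero functional $L$ on $\cP_s$ has $\omega_s(L)\ge14/15$.
\end{lemma}

\begin{proof}
For $s=1$ this is Lemma~\ref{lem:bias}. Let $s\ge2$. If $\ell\mapsto\ell\cdot L$ has rank at most one, then $L=\ev_a$ by Corollary~\ref{cor:rank}(a), and $\omega_s(L)=1$. Otherwise $\ell\cdot L\neq0$ with probability at least $7/10$, and the claim follows from~\eqref{eq:rec} by induction.
\end{proof}

\begin{lemma}[Gap lemma]\label{lem:gap}
Let $Q$ be a quadratic system with at most one solution, and let $s\ge1$. Let $W_s\subseteq\cP_s^*$ be the span of the evaluations at solutions of $Q$. If $L:\cP_s\to\F_2$ respects $Q$ and $L\notin W_s$, then
\[
\omega_s(L) ~\ge~ \frac{14}{15}\cdot(1.4)^{s-1}.
\]
\end{lemma}

\begin{proof}
For $s=1$, use Lemma~\ref{lem:nonzero}. Let $s\ge2$. We claim that $\ell\mapsto\ell\cdot L$ has rank at least two modulo $W_{s-1}$. Suppose not.

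If $Q$ has no solution, Corollary~\ref{cor:rank}(a) gives $L=\ev_a$. As $L$ respects $Q$, the point $a$ is a solution, a contradiction. If $Q$ has the unique solution $z$, then Corollary~\ref{cor:rank}(b) and $L\notin W_s$ give $L\in\{\ev_a,\ \ev_a+\ev_z\}$ for some $a\ne z$. Both $L$ and $\ev_z$ respect $Q$, so $\ev_a$ does too. Then $a$ is a second solution, again a contradiction.

By Lemma~\ref{lem:bias}, we have $\ell\cdot L\notin W_{s-1}$ with probability at least $7/10$. Since $\ell\cdot L$ respects $Q$, induction and~\eqref{eq:rec} give $\omega_s(L)\ge 2\cdot\frac7{10}\cdot\frac{14}{15}\cdot(1.4)^{s-2}$.
\end{proof}

\section{Codes from Quadratic Systems}\label{sec:codes}

Fix a quadratic system $Q$ in $n\ge1$ variables, and a set $O\subseteq[n]$ of \emph{output} variables. We say that $(Q,O)$ is \emph{injective} if distinct solutions have distinct restrictions to $O$. For $O=\emptyset$, this means that $Q$ has at most one solution. Let $\cO_s\subseteq\cP_s$ consist of the polynomials in the output variables, and let $\cA_O\subseteq\cO_1$ be the small-bias multiset of affine forms in these variables.

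\begin{definition}
For $t\ge3$ and a functional $L:\cP_{2t}\to\F_2$, let
\[
\Enc(L) ~=~ \big(L(u_1\cdots u_t\cdot\ell_1\cdots\ell_t)\big)_{u_1,\ldots,u_t\in\cA_O,\ \ell_1,\ldots,\ell_t\in\cA}\,.
\]
We define the code
\[
\cC_t(Q,O) ~=~ \{\Enc(L) ~:~ L \text{ respects } Q \text{ and vanishes on } \cO_t\}.
\]
\end{definition}

The block length is $N_0=|\cA_O|^t|\cA|^t=(n+1)^{O(t)}$. Since $|\cA_O|\ge2$ and $|\cA|\ge2n$, we have $N_0\ge\max\{4^t,(n+1)^t\}$. In particular $\dim\cP_{2t}\le N_0^2$, and the code can be constructed by linear algebra in time $\poly(N_0,|Q|)$. Throughout, we set
\[
\eps_t ~=~ 4^{-t}\qquad\text{and}\qquad \delta_t ~=~ \tfrac12\cdot(1.4)^t\cdot4^{-t},
\]
so that $1/N_0\le\eps_t\le\delta_t\le1$.

\subsection{Proof of distance}

\begin{theorem}\label{thm:distance}
If $(Q,O)$ is injective, then $\cC_t(Q,O)$ has distance at least $\delta_t$.
\end{theorem}

\begin{proof}
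For $1\le s\le t$ and a functional $L$ on $\cP_{s+t}$, define the vector-valued map
\[
\Lambda_L:\cO_s\to\cP_t^*,\qquad \Lambda_L(u)(p) ~=~ L(up).
\]
Call $L$ \emph{$s$-admissible} if it respects $Q$, vanishes on $\cO_s$, and has $\Lambda_L\ne0$. Let
\[
\psi_s(L) ~=~ 2^{s+t}\cdot\Pr\big[L(u_1\cdots u_s\cdot\ell_1\cdots\ell_t)=1\big] ~=~ 2^s\cdot\E_{u_1,\ldots,u_s\in\cA_O}\big[\omega_t(\Lambda_L(u_1\cdots u_s))\big].
\]
We prove by induction on $s$ that every $s$-admissible $L$ satisfies
\begin{equation}\label{eq:adm}
\psi_s(L) ~\ge~ (14/15)^2\cdot(1.4)^{s-1}.
\end{equation}

For $s=1$, Lemma~\ref{lem:bias} shows that $\Lambda_L(u)\neq0$ with probability at least $7/15$. Lemma~\ref{lem:nonzero} then gives~\eqref{eq:adm}. For $s\ge2$, consider the map $u\mapsto u\cdot\Lambda_L=\Lambda_{u\cdot L}$ on $\cO_1$.

\emph{Case 1: the map has rank at least two.} With probability at least $7/10$ over $u\in\cA_O$, we have $\Lambda_{u\cdot L}\ne0$. The functional $u\cdot L$ always respects $Q$ and vanishes on $\cO_{s-1}$, so in this event it is $(s-1)$-admissible. Since $\psi_s(L)=2\,\E_u[\psi_{s-1}(u\cdot L)]$, the bound follows by induction.

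\emph{Case 2: the map has rank at most one.} We apply Corollary~\ref{cor:rank}(a) in the output variables, with $U=\cP_t^*$. This gives $y\in\F_2^O$ and a nonzero $K\in\cP_t^*$ such that
\[
L(up) ~=~ u(y)\,K(p)\qquad\text{for all } u\in\cO_s,\ p\in\cP_t.
\]
(If $O=\emptyset$, this holds trivially.) Taking $u=1$ shows that $K$ is the restriction of $L$ to $\cP_t$. So $K$ respects $Q$, and $K(1)=0$. Taking $u=x_j+y_j$ for $j\in O$ shows that $K((x_j+y_j)p)=0$ for all $p\in\cP_{t-1}$. Thus $K$ respects the system
\[
Q_y ~=~ Q\cup\{x_j+y_j ~:~ j\in O\},
\]
which has at most one solution by injectivity. Since $K\ne0$ and $K(1)=0$, the functional $K$ is neither zero nor an evaluation, so Lemma~\ref{lem:gap} applies to it. Finally, $u_1(y)\cdots u_s(y)=1$ with probability exactly $2^{-s}$. Therefore
\[
\psi_s(L) ~=~ \omega_t(K) ~\ge~ \frac{14}{15}\cdot(1.4)^{t-1},
\]
which implies~\eqref{eq:adm} because $s\le t$.

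Every nonzero codeword is $\Enc(L)$ for a $t$-admissible $L$. Its weight is $4^{-t}\psi_t(L)$, and this is at least $\delta_t$ since $(14/15)^2/1.4>1/2$.
\end{proof}

\subsection{Received words}

For $y\in\F_2^O$, say that $L:\cP_{2t}\to\F_2$ is a \emph{target for $y$} if it respects $Q$ and satisfies $L(u)=u(y)$ for all $u\in\cO_t$. These are linear conditions on $L$. So in time $\poly(N_0,|Q|)$ we can find a target, or determine that none exists.

\begin{lemma}\label{lem:yes}
Let $z$ be a solution of $Q$ whose restriction to $O$ is $y$. Then a target for $y$ exists, and every target $L$ for $y$ satisfies
\[
\Enc(L) ~\in~ \Enc(\ev_z)+\cC_t(Q,O).
\]
Moreover, $\wt(\Enc(\ev_z))=\eps_t$, and $z$ can be computed from $\Enc(\ev_z)$ in time $\poly(N_0)$.
\end{lemma}

\begin{proof}
The functional $\ev_z$ is a target. For any target $L$, the sum $L+\ev_z$ respects $Q$ and vanishes on $\cO_t$. The $2t$ random forms in a coordinate are independent and each equals $1$ at $z$ with probability $1/2$, which gives the weight. To recover $z$, take any nonzero coordinate of $\Enc(\ev_z)$ and let $\ell_t$ range over $\cA$, keeping the other forms fixed. This reveals $\ell(z)$ for all $\ell\in\cA$, and these values determine $z$ by linear algebra.
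\end{proof}

\begin{lemma}\label{lem:no}
Let $O=\emptyset$, and suppose $Q$ has no solution. Then the code $\cC^+=\{\Enc(L): L\text{ respects }Q\}$ has distance at least $\delta_t$. If $L$ is a target, then $\Enc(L)\in\cC^+\setminus\cC_t(Q,\emptyset)$.
\end{lemma}

\begin{proof}
Here $\cA_O=\{0,1\}$, so $\wt(\Enc(L))=4^{-t}\,\omega_t(K)$, where $K$ is the restriction of $L$ to $\cP_t$. By Lemma~\ref{lem:gap}, this is at least $\delta_t$ whenever $L$ respects $Q$ and $K\ne0$. If $L$ is a target and $L'$ defines a codeword of $\cC_t(Q,\emptyset)$, then $(L+L')(1)=1$. Hence $\Enc(L+L')\neq0$.
\end{proof}

\section{Rate, Distance and Sparse Parity Checks}

The codes of Section~\ref{sec:codes} have a large ratio $\delta_t/\eps_t$, but their rate and distance are poor and their checks are dense. We now repair these, while losing only a constant factor in the ratio.

\begin{theorem}\label{thm:convert}
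For every $R\in(0,1)$, there are constants $\delta,w,\kappa>0$ and a deterministic algorithm with the following behavior. It is given a code $\cC\subseteq\F_2^{N_0}$ and rationals $1/N_0\le\eps_0\le\delta_0\le1$. In time $\poly(N_0)$, it outputs an injective linear map $\Phi:\F_2^{N_0}\to\F_2^N$ and a subspace $\cE\subseteq\F_2^N$ with $\cE\cap\mathrm{im}\,\Phi=\{0\}$, such that:
\begin{enumerate}
\item[(i)] The code $\Phi(\cC)+\cE$ has rate at least $R$, and is $w$-sparse via a matrix that is also output.
\item[(ii)] If $\wt(e)\le\eps_0$, then $\wt(\Phi(e))\le\kappa\cdot\eps_0/\delta_0$.
\item[(iii)] If $\cD\subseteq\F_2^{N_0}$ is any code of distance at least $\delta_0$, then $\Phi(\cD)+\cE$ has distance at least $\delta$.
\end{enumerate}
Moreover, $\delta$ can be taken to be any number in $(0,1/2)$ with $h(\delta)<1-R$, if the algorithm is allowed to be randomized. In this case $w$ and $\kappa$ depend on $R$ and $\delta$, and (iii) holds for each fixed $\cD$ with probability $1-2^{-\Omega(N)}$.
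\end{theorem}

\begin{proof}
Choose $\eta>0$ with $6\eta\le1-R$. For the randomized version, also require $h(\delta)\le1-R-6\eta$. We build $\Phi$ as a composition of injective linear maps.

\paragraph{Step 1: constant distance.}
Pad with zeros to a prime length $P\in[N_0,2N_0]$, and index the coordinates by $\F_P$. Let $m=\lceil1/\delta_0\rceil$, so that $m\le P$ and $m\le2/\delta_0$. Map $y$ to the word
\[
\Phi_1(y) ~=~ \Big(\sum_{j=1}^m r_j\cdot y_{\alpha+j\beta}\Big)_{\alpha,\beta\in\F_P,\ r\in S_m},
\]
of length $N_1=\poly(N_0)$. This map is injective since $S_m$ spans $\F_2^m$. Each index $\alpha+j\beta$ is uniform, so words of weight at most $\eps_0$ are mapped to words of weight at most $m\eps_0\le2\eps_0/\delta_0$.

Now let $\wt(y)\ge\delta_0$, and let $X$ count the $j\in[m]$ with $y_{\alpha+j\beta}=1$. Then $\mu=\E[X]\ge m\delta_0/2\ge1/2$. The indices are pairwise independent, so
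\[
\Pr[X\ge1] ~\ge~ \frac{\mu^2}{\E[X^2]} ~\ge~ \frac{\mu}{1+\mu} ~\ge~ \frac13.
\]
Hence $\wt(\Phi_1(y))\ge\frac13\cdot\frac7{15}>\frac17$.

\paragraph{Step 2: sparse checks.}
Take a parity check matrix for $\Phi_1(\cC)$ with at most $N_1$ rows. Repeat each coordinate $Z=\lceil N_1/\eps_0\rceil$ times. For each row, append the successive partial sums of the coordinates appearing in that row. This is a linear map on all words, and the number of appended coordinates is at most $N_1^2\le\eps_0N_1Z$.

The image of $\Phi_1(\cC)$ is described by the following checks:
\begin{itemize}
\item Consecutive copies of a coordinate are equal.
\item Each partial sum for row $k$ equals the previous one (if any) plus the $k$-th copy of the next coordinate in that row.
\item The last partial sum of each row is zero.
\end{itemize}
This description is $3$-sparse. The new length $N_2$ is at most $2N_1Z$. So words of weight at least $\delta_0$ in $\F_2^{N_0}$ now have weight at least $1/14$, and words of weight at most $\eps_0$ now have weight at most $3\eps_0/\delta_0$.

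\paragraph{Step 3: high rate.}
Take a code from Theorem~\ref{thm:ss} of length $M\in[N_2/\eta,\ O_\eta(N_2)]$, and place it on $M$ new coordinates. Let $\cE$ be this code, extended by zeros on the old coordinates, and extend $\Phi$ by zeros on the new ones. The sum $\Phi(\cC)+\cE$ is then a direct sum of two sparse codes, and its rate is at least $(1-\eta)/(1+\eta)\ge1-2\eta\ge R$. For every $\cD$ as in (iii), the code $\Phi(\cD)+\cE$ has distance at least
\[
\frac{\min\{N_2/14,\ \delta_1M\}}{N_2+M} ~\ge~ \delta_2,
\]
for a constant $\delta_2>0$ depending only on $\eta$. This proves the deterministic statement.

For the randomized statement, we apply two more injective linear maps to the whole space, and replace $\Phi$ and $\cE$ by their images. We may assume that the length is larger than any given constant, by increasing $Z$.

\paragraph{Step 4: AEL amplification.}
Let $\lambda=\eta\delta_2/2$, and choose a constant $d\ge4/\eta$ for which $(n',d,\lambda)$-expanders are available. The inner code is a Reed--Solomon code of length $d$ over $\F_{2^a}$, where $a=\lceil\log_2d\rceil$, with dimension $k=\lceil(R+3\eta)d\rceil$. Its distance is at least $1-R-4\eta$.

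Split each word into $n'$ blocks of $ka$ bits, padding the last block with zeros, and apply the AEL map. The result has $n'$ symbols of $b=da$ bits each, and we set $N=bn'$. The rate is at least $(1-3\eta)(R+3\eta)\ge R$. A word of weight at least $\delta_2$ has at least a $\delta_2/2$ fraction of nonzero blocks. By Theorem~\ref{thm:ael}, every nonzero word of $\Phi(\cD)+\cE$ now has at least $\theta n'$ nonzero symbols, where $\theta=1-R-5\eta$.

\paragraph{Step 5: random concatenation.}
Apply an independent, uniformly random invertible linear map of $\F_2^b$ to each symbol. We bound the expected number of nonzero words of weight less than $\delta$, following Thommesen~\cite{Tho83}.

Fix a set of $u\ge\theta n'$ symbols. Before this step, a codeword supported on this set is determined by any $u-\lceil\theta n'\rceil+1$ of these symbols. So there are at most $2^{b(u-\theta n'+1)}$ such codewords. A codeword with exactly this support is mapped to a uniformly random word with the same support, and there are $(2^b-1)^u\ge2^{bu-n'}$ such words. At most $2^{h(\delta)bn'}$ of them have weight less than $\delta$. We sum over the at most $2^{n'}$ supports, and use $\theta-h(\delta)\ge\eta$ and $\eta b\ge4$. The expected number is at most
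\[
2^{n'}\cdot2^{b(1-\theta n')}\cdot2^{h(\delta)bn'}\cdot2^{n'} ~\le~ 2^{b-2n'} ~=~ 2^{-\Omega(N)}.
\]
This proves (iii).

In Steps 4 and 5, each input bit affects at most $db$ output bits, so (ii) is preserved up to a constant factor. Each block can be recovered linearly from its $d$ neighboring symbols. So the final code is described by the checks of the inner code at each left vertex, the checks on the padding bits, and the checks from Step 3 rewritten in terms of these symbols. Each check involves a bounded number of bits, and each bit appears in a bounded number of checks, with bounds depending only on $R$ and $\eta$. This proves (i).
\end{proof}

\section{Hardness of Decoding}

\subsection{Bounded distance decoding}

In the problem $\mathrm{GapBDD}(R,\delta,w,\eps)$, the input is a $w$-sparse code $\cC\subseteq\F_2^N$ and a word $y\in\F_2^N$. The code is promised to have rate at least $R$ and distance at least $\delta$. The task is to distinguish $\Delta(y,\cC)\le\eps$ from $\Delta(y,\cC)\ge\delta$. An algorithm that decodes from an $\eps$ fraction of errors solves this problem, since its output can be checked.

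\begin{theorem}\label{thm:np}
Let $R\in(0,1)$ and $\delta\in(0,1/2)$ satisfy $h(\delta)<1-R$. There is a constant $w$ such that the following hold.
\begin{enumerate}
\item[(a)] For every constant $\eps\in(0,\delta/2)$, if $\mathrm{GapBDD}(R,\delta,w,\eps)$ can be solved in randomized polynomial time, then $\cl{NP}=\cl{RP}$.
\item[(b)] For every $\gamma\in(0,1)$, if the problem with $\eps=2^{-(\log N)^{1-\gamma}}$ can be solved in randomized quasi-polynomial time, then so can every problem in $\cl{NP}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $w$ and $\kappa$ be as in the randomized version of Theorem~\ref{thm:convert}. Given a formula of size $\nu$, apply Theorem~\ref{thm:vv}. Let $Q$ be the quadratic system of the resulting circuit, together with the equation saying that the circuit outputs $1$. It has $n=\poly(\nu)$ variables, and we may assume $n\ge\nu$ by adding variables constrained to be zero.

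Take $O=\emptyset$ and a parameter $t\ge3$, and compute a target $L$. If there is none, then $Q$ has no solution by Lemma~\ref{lem:yes}, and we reject. Otherwise, apply Theorem~\ref{thm:convert} to $\cC=\cC_t(Q,\emptyset)$ with $\eps_0=\eps_t$ and $\delta_0=\delta_t$. We output the instance
\[
\cC' ~=~ \Phi(\cC)+\cE,\qquad y' ~=~ \Phi(\Enc(L)).
\]
The code $\cC'$ is $w$-sparse and has rate at least $R$. Its length satisfies $\nu\le N\le\nu^{O(t)}$.

Suppose that $Q$ has exactly one solution. By Theorem~\ref{thm:distance}, the code $\cC$ has distance at least $\delta_t$. So $\cC'$ has distance at least $\delta$, except with probability $2^{-\Omega(N)}$. By Lemma~\ref{lem:yes} and property (ii),
\[
\Delta(y',\cC') ~\le~ \kappa\cdot\eps_t/\delta_t ~=~ 2\kappa\cdot(1.4)^{-t}.
\]

Suppose that $Q$ has no solution. Apply property (iii) to the code $\cC^+$ of Lemma~\ref{lem:no}. Except with probability $2^{-\Omega(N)}$, the code $\Phi(\cC^+)+\cE$ has distance at least $\delta$. It contains both $\cC'$ and $y'$. Also $y'\notin\cC'$, because $\Enc(L)\notin\cC$, the map $\Phi$ is injective, and its image meets $\cE$ only in zero. Hence $\cC'$ has distance at least $\delta$, and $\Delta(y',\cC')\ge\delta$.

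Choose $t$ with $2\kappa\cdot(1.4)^{-t}\le\eps$, and run the assumed algorithm with its error probability reduced to $2^{-\nu}$. An unsatisfiable formula is accepted with probability $2^{-\Omega(\nu)}$, and a satisfiable one with probability $\Omega(1/\nu)$. So $O(\nu)$ repetitions decide satisfiability with bounded error.

In (a), $t$ is a constant. We get $\cl{NP}\subseteq\cl{BPP}$, which implies $\cl{NP}=\cl{RP}$. In (b), take $t=\lceil(\log\nu)^{2/\gamma}\rceil$. Then $N$ is quasi-polynomial in $\nu$, and $\log N=O(t^{1+\gamma/2})$. Thus $(\log N)^{1-\gamma}=o(t)$, and the requirement on $t$ holds for large $\nu$.
\end{proof}

\subsection{Explicit families}

We first show that inverting any injective function reduces, input by input, to decoding one fixed code.

\begin{lemma}\label{lem:invert}
For every $R\in(0,1)$ there are $\delta,w,\kappa>0$ such that the following holds. Given a circuit $F$ computing an injective function, and $t\ge3$, one can deterministically construct a $w$-sparse code $\cC_{F,t}\subseteq\F_2^N$ with rate at least $R$ and distance at least $\delta$. The length satisfies $|F|\le N\le|F|^{O(t)}$, and the construction takes time $\poly(N)$.

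Moreover, each input $x$ has an associated error vector $e_x\in\F_2^N$, with $\wt(e_x)\le2\kappa\cdot(1.4)^{-t}$. In time $\poly(N)$, one can compute $e_x$ from $x$, compute $x$ from $e_x$, and compute some word of the coset $e_x+\cC_{F,t}$ from $F(x)$.
\end{lemma}

\begin{proof}
Here $|F|\ge2$ counts inputs and gates. Let $Q$ be the quadratic system of the circuit, and let $O$ be the set of variables for its output gates. The pair $(Q,O)$ is injective. Apply the deterministic version of Theorem~\ref{thm:convert} to $\cC_t(Q,O)$, with $\eps_0=\eps_t$ and $\delta_0=\delta_t$, and let $\cC_{F,t}=\Phi(\cC_t(Q,O))+\cE$. Its distance is at least $\delta$ by Theorem~\ref{thm:distance}.

Let $z$ be the solution of $Q$ corresponding to $x$, and set $e_x=\Phi(\Enc(\ev_z))$. Given $F(x)$, we compute a target $L$ for $F(x)$ and output $\Phi(\Enc(L))$. All the claims now follow from Lemma~\ref{lem:yes}, property (ii), and the injectivity of $\Phi$.
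\end{proof}

\begin{theorem}\label{thm:up}
For every $R\in(0,1)$ there are $\delta,w>0$ such that the following are equivalent.
\begin{enumerate}
\item[(a)] $\cl{P}\ne\cl{UP}$.
\item[(b)] There is an explicit family of $w$-sparse codes, with rate at least $R$ and designed distance $\delta$, such that for no constant $\eps>0$ can it be decoded from an $\eps$ fraction of errors in deterministic polynomial time.
\item[(c)] There is an explicit family of codes which cannot be decoded in deterministic polynomial time from all error patterns of weight less than half the designed distance.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (b) implies (c). To see that (c) implies (a), suppose $\cl{P}=\cl{UP}$ and fix an explicit family. Consider the language of triples $(i,y,j)$ for which there is a vector $e$, of weight less than half the designed distance of $\cC_i$, with $y+e\in\cC_i$ and $e_j=1$. There is at most one such $e$. To verify it, we run the construction of $\cC_i$ for $\poly(|y|)$ steps, and reject if it does not produce a code of length $|y|$. So the language is in $\cl{UP}$, and hence in $\cl{P}$. Deciding it for each $j$ recovers $e$.

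Now assume (a), and fix a language in $\cl{UP}\setminus\cl{P}$. Let $V$ be its verifier, with witnesses $\pi$ of length exactly $m=\poly(\nu)$ for inputs $\sigma$ of length $\nu$. As in~\cite{Ko85,GS88}, define
\[
F_\nu(\sigma,\pi) ~=~ \begin{cases}(1,\sigma,0^m)&\text{if } V(\sigma,\pi)\text{ accepts},\\ (0,\sigma,\pi)&\text{otherwise.}\end{cases}
\]
This function is injective, and a circuit for it can be built in time $\poly(\nu)$. Our family consists of the codes $\cC_{F_\nu,t}$ of Lemma~\ref{lem:invert}, for all $\nu\ge1$ and $t\ge3$.

Suppose the family can be decoded from an $\eps$ fraction of errors in polynomial time. Fix a constant $t$ with $2\kappa\cdot(1.4)^{-t}<\min\{\eps,\delta/2\}$. Given $\sigma$, run the procedure of Lemma~\ref{lem:invert} on the value $(1,\sigma,0^m)$ to get a received word. Decode it, extract a candidate $(\sigma,\pi)$ from the error vector, and accept if $V(\sigma,\pi)$ accepts. We reject if any step fails or exceeds its time bound.

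If $\sigma$ has a witness $\pi$, then the received word lies in $e_{(\sigma,\pi)}+\cC_{F_\nu,t}$. This error vector has weight less than $\delta/2$, so the decoder finds it and we accept. If $\sigma$ has no witness, we never accept. The algorithm runs in time $\nu^{O(t)}$, contradicting the choice of the language.
\end{proof}

The same proof applies to non-uniform decoders. If $\cl{UP}\not\subseteq\cl{P}/\poly$, then the family in (b) can be chosen to have no decoding circuits of polynomial size, so unlimited preprocessing of the code does not help. We also obtain hardness on average.

\begin{corollary}\label{cor:owf}
Suppose there is an injective one-way function. For every $R\in(0,1)$ there are $\delta,w>0$ such that, for every $\eps\in(0,\delta/2)$, the following holds. There is an explicit family of $w$-sparse codes with rate at least $R$ and distance at least $\delta$, and an efficiently samplable distribution on errors of weight at most $\eps$. No randomized polynomial time algorithm recovers a uniformly random codeword, corrupted by an error from this distribution, with non-negligible probability.
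\end{corollary}

\begin{proof}
Let $F_\nu$ be a circuit for the function on inputs of length $\nu$, with outputs padded injectively to a common length. Use the codes $\cC_{F_\nu,t}$ for a constant $t$ with $2\kappa\cdot(1.4)^{-t}\le\eps$, and the error $e_x$ for a uniformly random $x$. Given $F_\nu(x)$, compute a word of $e_x+\cC_{F_\nu,t}$ and add a uniformly random codeword. The result is distributed as a uniformly random codeword plus $e_x$. Recovering this codeword gives $e_x$, and hence $x$.
\end{proof}

\begin{remark}
Only Step 5 in the proof of Theorem~\ref{thm:convert} uses randomness. If we stop after Step 4, we get explicit AEL codes over a constant alphabet, with rate at least $R$ and distance at least $1-R-5\eta$. An $\eps'$ fraction of erroneous bits before Step 4 gives an $O_\eta(\eps')$ fraction of erroneous symbols after it. So if $\cl{P}\ne\cl{UP}$, these codes cannot be decoded in polynomial time from any constant fraction of errors. The AEL decoders of~\cite{JST23,ST25} assume that the outer code is efficiently unique-decodable. This shows that the assumption cannot be weakened to the outer code being an LDPC code of constant distance.
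\end{remark}

\end{document}
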